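\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\Sd{{\mathbb S}^d}
\def\cP{{\mathcal P}}
\def\cM{{\mathcal M}}
\def\cS{{\mathcal S}}
\def\cR{{\mathcal R}}
\def\1{{\mathbf 1}}
\newcommand\A[1]{{\bf (#1)}}
\newtheorem{THM}{Theorem}
\newtheorem{PROP}{Proposition}
\newtheorem{LEMME}{Lemma}
\theoremstyle{remark}
\newtheorem{REM}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[A dichotomy for perturbed diffusions]{Stability of Densities for Perturbed Diffusions with Measurable Coefficients: a Dichotomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how the law of a uniformly elliptic diffusion can respond to a perturbation of its diffusion matrix when no regularity is available. For every open convex class of matrices there are only two possibilities. Either weak uniqueness holds for all measurable coefficients, and the densities are Lipschitz functions of the coefficients in space-time $L^1$. Or weak uniqueness fails, and smooth coefficients that are arbitrarily close in the sup norm can produce laws that stay a fixed distance apart. In dimension $d\ge3$ the transition occurs at an ellipticity constant $\Lambda_d$, and $\Lambda_d-1$ has exact order $d^{-1/2}$.

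\medskip\noindent\textsc{R\'esum\'e.}
Pour toute classe ouverte et convexe de matrices de diffusion, l'unicit\'e en loi pour les coefficients mesurables \'equivaut \`a la d\'ependance lipschitzienne des densit\'es. \`A d\'efaut, il n'existe aucun module de continuit\'e. Pour $d\ge 3$, l'ellipticit\'e critique v\'erifie $\Lambda_d-1\asymp d^{-1/2}$.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Setting.}
Let $W$ be a $d$-dimensional Brownian motion. Consider the equation
\begin{equation}\label{SDE}
dX_t=\sigma(t,X_t)\,dW_t
\end{equation}
and its perturbation $dX'_t=\sigma'(t,X'_t)\,dW_t$. The matrices $a=\sigma\sigma^*$ and $a'=\sigma'\sigma'^*$ are Borel, bounded and uniformly elliptic.

For coefficients that are H\"older continuous in space, Konakov, Kozhina and Menozzi \cite{KKM} bound the difference of the transition densities by a Gaussian kernel times the H\"older norm of $\sigma-\sigma'$. Their constant depends on the H\"older norms of $\sigma$ and $\sigma'$. The estimates of Bogachev \textit{et al.} \cite{BRS} and Huang \textit{et al.} \cite{HRW} also need some regularity. When a coefficient is estimated or misspecified, however, its small scale regularity is usually unknown. For a single diffusion, the estimates of Krylov and Safonov \cite{KS} depend on ellipticity alone. It is natural to ask whether there is a stability estimate of the same kind.

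A second, older, question is whether \eqref{SDE} has a unique weak solution. This is so for continuous coefficients \cite{SV}, for VMO coefficients \cite{K07}, in dimension one, and for time-independent coefficients in the plane. There are also positive results under conditions of Cordes type \cite{Cor}, see \cite{Dok,K04}. Nadirashvili \cite{Nad} and Safonov \cite{Saf} showed that uniqueness can fail when $d\ge3$.

We prove that these two questions are equivalent. Uniqueness for all measurable coefficients in a class forces a Lipschitz estimate for the densities. One example of non-uniqueness destroys every modulus of continuity, even among smooth coefficients. We then locate the transition between the two regimes, up to a universal factor.

\subsection{Assumptions and Main Results.}
Let $\Sd$ be the space of symmetric $d\times d$ matrices, with $A:B={\rm Tr}(AB)$ and $|A|^2=A:A$.
\begin{trivlist}
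\item[\A{A1}] \textbf{(Ellipticity class).} $U$ is a nonempty open convex subset of $\Sd$ made of positive definite matrices.
\item[\A{A2}] \textbf{(Coefficients).} The diffusion matrices take their values in a compact convex set $K\subset U$.
\end{trivlist}
The letter $K$ always denotes such a set. We write $\cM(K)$ for the Borel maps $\R^{1+d}\to K$, and $\cS(K)$ for those which are smooth with bounded derivatives of all orders. For $a\in\cM(K)$, weak solutions of \eqref{SDE} exist from any starting point $(s,x)$ and have a density for almost every $t>s$ \cite{K80}. When the solution is unique we denote this density by $p_a(s,t,x,\cdot)$.

\begin{THM}[Dichotomy]\label{T1}
Under \A{A1}, exactly one of the following holds.

\smallskip\noindent\A{S} \textbf{The class $U$ is stable.} For every $K\subset U$:
\begin{itemize}
\item[(i)] Weak uniqueness holds for every $a\in\cM(K)$ and every starting point.
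\item[(ii)] There is $q_0<\infty$ such that, for all $T>0$, $q\in[q_0,\infty]$, $a,a'\in\cM(K)$ and $(s,x)$,
\begin{equation}\label{TV}
\int_s^{s+T}\!\!\int_{\R^d}|p_a-p_{a'}|(s,t,x,y)\,dy\,dt\le C(K,T,q)\,\|a-a'\|_{L^q(\R^{1+d})}.
\end{equation}
Also, for every $t>s$ and every $1$-Lipschitz function $f$,
\begin{equation}\label{W1}
|\E_{s,x}f(X_t)-\E_{s,x}f(X'_t)|\le C(K)\sqrt{t-s}\,\|a-a'\|_\infty.
\end{equation}
\end{itemize}

\noindent\A{I} \textbf{The class $U$ is unstable.} For every $A\in U$ there are $K\subset U$ and $\rho>0$ such that:
\begin{itemize}
\item[(i)] Whenever $|A'-A|\le\rho$, there are $a_n,a'_n\in\cS(K)$ with $\|a_n-a_n'\|_\infty\to0$ whose transition probabilities converge weakly to those of the Brownian motions with covariances $A$ and $A'$ respectively.
\item[(ii)] For some $a\in\cM(K)$, weak uniqueness fails from every starting point.
\end{itemize}
\end{THM}

The usual ellipticity classes are $U_\Lambda=\{A:\Lambda^{-1}I<A<\Lambda I\}$, $\Lambda>1$. Set
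$$\Lambda_d:=\sup\{\Lambda:\ U_\Lambda\text{ is stable}\}.$$
Thus \eqref{TV} and \eqref{W1} hold with no regularity assumption for ellipticity constants $\Lambda<\Lambda_d$. For $\Lambda>\Lambda_d$, no function of $\|a-a'\|_\infty$ that tends to zero at the origin controls even the bounded Lipschitz distance of the laws.

\begin{THM}[Critical ellipticity]\label{T2}
We have $\Lambda_1=\infty$ and $\Lambda_d\ge1+d^{-1/2}$ for all $d$. There is a universal $C_0$ such that
$$1+\frac1{\sqrt d}\le\Lambda_d\le1+\frac{C_0}{\sqrt d},\qquad d\ge3.$$
For $d\ge15000$, the conclusions of \A{I} hold, with $A=I$ and some $A'\ne I$, for coefficients that are diagonal, independent of time, and have all their eigenvalues within $120/\sqrt d$ of $1$.
\end{THM}

In particular, no fixed ellipticity ratio larger than one guarantees weak uniqueness in all dimensions, even for time-independent coefficients. The order $d^{-1/2}$ allowed by the Cordes condition is optimal.

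\begin{REM}[About the norms]
The pointwise bound of \cite{KKM} has no counterpart at this level of generality. The law at a prescribed time can be singular even for a continuous coefficient \cite{FK}. This is why \eqref{TV} is integrated in time.
\end{REM}

\begin{REM}[About the scope]
By the Girsanov theorem, a bounded drift does not affect the statements on uniqueness. We prove \eqref{TV} and \eqref{W1} only without drift. We do not compute $\Lambda_d$, and we do not address the finiteness of $\Lambda_2$.
\end{REM}

\subsection{On Some Related Applications.}
\subsubsection{Model Sensitivity.}
Suppose that $X$ describes the prices of $d$ assets. If $\Lambda<\Lambda_d$, then by \eqref{W1} an error $\delta$ on the local covariance changes the price of a Lipschitz pay-off by $O(\delta)$, however rough the two models are. If $\Lambda>\Lambda_d$, uniform accuracy of the calibration does not by itself control the prices.

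\subsubsection{Mollification and Markov Chains.}
In a stable class, \eqref{TV} bounds the effect of any mollification by the $L^q$ error on the coefficient. This applies to discontinuous diffusion matrices. In an unstable class, the Euler schemes of $a_n$ and $a_n'$ inherit \A{I}(i) when their steps are small enough. The Markov chain estimate of \cite{KKM} then has no version that is uniform in the step and free of regularity assumptions.

\medskip
The proof of Theorem \ref{T1} rests on one property \A{H} of the class, an $L^1$ bound for Hessians along the trajectories of periodic diffusions. Section \ref{S2} shows that \A{H} improves itself into a Calder\'on--Zygmund estimate. We use there an absorption argument in the manner of Simon \cite{Sim}, and level set arguments in the manner of Gehring \cite{Geh} and Caffarelli \cite{Caf}. Hessian estimates weighted by the law of a diffusion are studied, in $L^2$, by Long and Zhao \cite{LZ}. Section \ref{S3} deduces \A{S}.

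Section \ref{S4} shows that any failure of \A{H} yields a periodic medium that amplifies perturbations, and iterates it to obtain \A{I}. Section \ref{S5} proves Theorem \ref{T2}. The use of iterated homogenization to produce non-uniqueness goes back to \cite{Nad,Saf}. Amplification cycles for Hessians appear in Conti \textit{et al.} \cite{CFM} and in the recent counterexample to $W^{1,1}$ estimates of Le, Sun and Tran \cite{LST}. Those works construct particular examples, whereas Theorem \ref{T1} requires an amplifier in every class where \A{H} fails.

\section{Derivation of Hessian Bounds along the Trajectories}\label{S2}
\subsection{Notation and Classical Estimates.}
Write $z=(t,x)$, $Z_s=(s,X_s)$ and $\cP_a=\partial_t+\frac12a:D^2$. For $a\in\cS(K)$, $\E^a_z$ refers to the diffusion started at $z$. Let $Q_r(z)=[t,t+r^2)\times B_r(x)$ and $Q_r=Q_r(0)$. We denote by $\tau_r$ the exit time of $Z$ from the cylinder of radius $r$ based at its starting point. Unless stated otherwise, $C\ge1$ and $\kappa\in(0,1]$ depend only on $K$ and may vary. The classes $\cS(K)$ and $\cM(K)$ are invariant under translations and parabolic dilations.

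We use four facts, all uniform over $\cS(K)$.
\begin{trivlist}
\item[\A{E1}] (Krylov's estimate \cite{K80,K87}.) For $a\in\cM(K)$ and any weak solution started at time $t$,
$$\E\int_t^{t+T}|g|(Z_s)\,ds\le C(K,T)\sup_{z}\|g\|_{L^{d+1}(Q_1(z))}.$$
If $u\in C^{1,2}(\overline Q_r)$ and $r\le2$, then $\sup_{Q_r}|u|\le\sup_{\partial'Q_r}|u|+C\|\cP_au\|_{L^{d+1}(Q_r)}$. Here $\partial'$ is the lateral and terminal boundary. If $a_n\to a$ a.e.\ in $\cM(K)$, the corresponding solutions are tight and their limit points solve the equation for $a$.
\item[\A{E2}] (Krylov--Safonov \cite{KS,K87}.) There is $\alpha\in(0,1)$ such that $\|u\|_{C^\alpha(Q_r)}\le C(r)\sup_{Q_1}(|u|+|\cP_au|)$ for $r<1$. Nonnegative solutions of $\cP_au=0$ satisfy the parabolic Harnack inequality.
\item[\A{E3}] If $\Gamma\subset Q_1$ and $|\Gamma|\ge\gamma>0$, then $\E^a_0\int_0^{\tau_2}\1_\Gamma(Z_s)\,ds\ge\kappa(\gamma)>0$. This is \cite[Theorem 3.1]{K12} for sets lying in the later half of a cylinder. The general case follows by a covering and the Harnack inequality.
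\item[\A{E4}] (Parabolic form of Lin's estimate, \cite[Theorem 1.9]{K12}.) For some $\gamma_0>0$,
$$\int_{Q_1}|D^2u|^{\gamma_0}\le C\sup_{Q_1}(|u|+|\cP_au|)^{\gamma_0}.$$
\end{trivlist}

Let $\E^a_{\rm un}$ correspond to a start at time $0$ from the uniform law on $[0,2\pi]^d$. The property that separates the two regimes is the following.
\begin{trivlist}
\item[\A{H}] For every $K\subset U$, every $T>0$ and every trigonometric polynomial $f$,
$$\sup_a\ \E^a_{\rm un}\int_0^T|D^2u|(Z_t)\,dt<\infty,\qquad u(z)=\E^a_zf(X_T),$$
where $a$ runs over the elements of $\cS(K)$ that are $2\pi$-periodic in each space variable.
\end{trivlist}

The aim of this section is the next estimate.

\begin{PROP}[Calder\'on--Zygmund estimate along the trajectories]\label{CZ}
Assume \A{H}. For every $K$ there is $\nu\in(0,1]$ with the following property. If $a\in\cS(K)$ and $u\in C_b^\infty([s,\infty)\times\R^d)$ vanishes for $t\ge s+T$, then for all $x$,
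$$\E^a_{s,x}\int_s^{s+T}|D^2u|^{1+\nu}(Z_t)\,dt\le CT\,\|\cP_au\|_\infty^{1+\nu}.$$
\end{PROP}

\subsection{Localization.}
\begin{LEMME}[Interior $L^1$ bound]\label{LOC}
Assume \A{H}. If $a\in\cS(K)$ and $u$ is a smooth solution of $\cP_au=0$ on $\overline{Q_r(z)}$, then
\begin{equation}\label{loc}
\E^a_z\int_t^{\tau_{r/2}}|D^2u|(Z_s)\,ds\le C\sup_{Q_r(z)}|u|.
\end{equation}
\end{LEMME}
\begin{proof}
Fix $a$ and $r_0$. Let $C_*$ be the best constant in \eqref{loc} over all $z$, all $r\le r_0$ and all $u$. It is finite by the Schauder estimates. We show that $C_*\le C+C_*/2$. After scaling, we may take $z=0$, $r=1$ and $|u|\le1$, and use \eqref{loc} with the constant $C_*$ for all radii at most $1$.

We first record a chaining bound. Let $\theta\le\theta'$ be stopping times with $\theta'-\theta\le T'$, and let $\rho\le 1$. Suppose that $\cP_av=0$ and $|v|\le M$ on $\overline{Q_\rho(Z_s)}$ for $\theta\le s<\theta'$. Then
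\begin{equation}\label{chain}
\E\Big[\int_\theta^{\theta'}|D^2v|(Z_s)\,ds\,\Big|\,\mathcal F_\theta\Big]\le CC_*M(1+T'\rho^{-2}).
\end{equation}
Indeed, restart at the successive exit times from cylinders of radius $\rho/2$. Each step contributes at most $C_*M$. It lasts at most $\rho^2/4$, and at least $\kappa\rho^2$ in conditional mean. So the expected number of steps begun before $\theta'$ is at most $C(1+T'\rho^{-2})$.

Let $h=1/(4N)$, where $N\ge64$ is an integer, and cut $[0,1/4]$ into the intervals $I_j=[jh,(j+1)h]$.

\textit{The interval $I_0$.} By \A{E2}, $|u-u(0)|\le Ch^{\alpha/4}$ on $Q_{2h^{1/4}}$. The contribution up to time $\tau_{h^{1/4}}$ is thus at most $CC_*h^{\alpha/4}$. The event $\{\tau_{h^{1/4}}<h\}$ has probability at most $Ch^{1/2}$, and on it we apply \eqref{chain} with $\rho=1/4$. In total, $I_0$ contributes at most $CC_*h^{\alpha/4}$.

\textit{The intervals $I_j$, $j\ge1$.} Put $T_j=(j+2)h$. By \A{E2}, $u(T_j,\cdot)$ belongs to a compact subset of $C(\overline B_{7/8})$ that depends only on $K$. Hence there is a trigonometric polynomial $f$, taken from a finite family depending only on $K$ and $h$, with
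$$|f|\le1,\qquad |f-u(T_j,\cdot)|\le h^2\ \text{ on }B_{7/8}.$$
Choose a space-periodic $\tilde a\in\cS(K)$ equal to $a$ on $\R\times B_1$, which is possible since $K$ is convex. Let $\tilde u(z)=\E^{\tilde a}_zf(X_{T_j})$ and $v=u-\tilde u$.

The process moves by $1/8$ within time $2h$ with probability at most $Ch^2$. Therefore $|v|\le Ch^2$ on $[jh,T_j]\times B_{3/4}$. By \eqref{chain} with $\rho=\sqrt h$, the contribution of $v$ on $I_j$ is at most $CC_*h^2$.

The contribution of $\tilde u$ is at most $w(0)$, where $w(z)=\E^{\tilde a}_z\int_{I_j}|D^2\tilde u|(Z_s)ds$. The function $w$ is a nonnegative solution of $\cP_{\tilde a}w=0$ for $t<h$. The Harnack inequality gives $w(0)\le C(h)\inf_{B_1}w(-1,\cdot)$. By \A{H}, applied on the time interval $[-1,T_j]$, this is bounded in terms of $K$ and $h$ only.

Summing over $j$ gives $C_*\le CC_*h^{\alpha/4}+C(K,h)$. It remains to take $h$ small.
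\end{proof}

\subsection{Self-Improvement: Proof of Proposition \ref{CZ}.}
Define
$$\Omega(z,r)=r^{-2}\inf_\ell\sup_{Q_r(z)}|u-\ell|,$$
where $\ell$ runs over the affine functions of $x$.

\begin{LEMME}[Controls on one cylinder]\label{CYL}
Assume \A{H}. For each $N\ge1$ there is $\eta_N>0$ with the following property. Let $a\in\cS(K)$ and let $u$ be smooth on $[0,\infty)\times\R^d$. Suppose that $\Omega(0,1)=1$, that $\Omega(0,r)\le1$ for $r\ge1$, and that $|\cP_au|\le\eta_N$. Then
$$\E^a_0\int_0^{\tau_4}(|D^2u|\wedge N)(Z_t)\,dt\le C,\qquad \E^a_0\int_0^{\tau_4}\1_{\{|D^2u|>\kappa\}}(Z_t)\,dt\ge\kappa,$$
where $C$ and $\kappa$ do not depend on $N$.
\end{LEMME}
\begin{proof}
\textit{Upper bound.} Subtract an affine function so that $|u|\le64$ on $Q_8$. Let $\chi$ be a fixed compactly supported cut-off equal to $1$ on $Q_8$, and set
$$v(z)=-\E^a_z\int_t^\infty(\chi\cP_au)(Z_s)\,ds.$$
Then $|v|+|\cP_av|\le C\eta_N$, and $\cP_a(u-v)=0$ on $Q_8$. Lemma \ref{LOC} bounds the contribution of $u-v$ by $C$. By \A{E1} and \A{E4}, that of $v$ is at most
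$$16+CN\,|\{|D^2v|>1\}\cap Q_4|^{1/(d+1)}\le16+CN\eta_N^{\gamma_0/(d+1)}.$$
This is at most $17$ if $\eta_N$ is small.

\textit{Lower bound.} By \A{E3}, it is enough to find $\kappa$ such that $|\cP_au|\le\kappa$ implies $|\{|D^2u|>\kappa\}\cap Q_2|\ge\kappa$. If there is none, we obtain pairs $(a_n,u_n)$ satisfying the hypotheses on $\Omega$, with $|\cP_{a_n}u_n|\le1/n$ and $|\Gamma_n|\le1/n$, where $\Gamma_n=\{|D^2u_n|>1/n\}\cap Q_2$. We may assume $|u_n|\le4$ on $Q_2$. By \A{E2}, a subsequence converges uniformly on $\overline Q_{3/2}$ to some $u$, which satisfies $\Omega(0,1)=1$.

Fix a positive definite matrix $B$. Let $c_n=a_n$ on $\Gamma_n$ and $c_n=B$ elsewhere. Then $\cP_{c_n}u_n\to0$ uniformly on $Q_2$. Let $w$ solve $\cP_Bw=0$ in $Q_{3/2}$ with $w=u$ on $\partial'Q_{3/2}$. For $r<3/2$ we have $|\cP_{c_n}w|\le C(r,B)\1_{\Gamma_n}$ on $Q_r$. Apply the maximum principle of \A{E1} to $u_n-w$ and let $n\to\infty$. This gives
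$$\sup_{Q_r}|u-w|\le\sup_{\partial'Q_r}|u-w|.$$
Letting $r\uparrow3/2$ yields $u=w$. So $u$ is smooth and $\cP_Bu=0$ for every $B$. It follows that $D^2u=0$ and $\partial_tu=0$, which contradicts $\Omega(0,1)=1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{CZ}]
By scaling, take $(s,x)=0$, $T=1$ and $|\cP_au|\le1$. Then $|u|\le1$. Put
$$Y_t=|D^2u|(Z_t),\qquad\mu(\lambda)=\E^a_0\int_0^\infty\1_{\{Y_t>\lambda\}}dt,\qquad\vartheta=8\sqrt d.$$
The function $\mu$ is at most $1$ and vanishes for large $\lambda$. Fix $N>\vartheta$ and $\lambda\ge\lambda_0:=1/\eta_N$.

Suppose that $|D^2u(z)|\ge\vartheta\lambda$. A second difference along a suitable eigenvector gives $4\Omega(z,r)\ge8\lambda-O(r)$, uniformly in such $z$. Also $\Omega(z,r)\le r^{-2}$. Hence
$$R(z)=\max\{r:\ \Omega(z,r)\ge\lambda\}$$
is well defined, upper semicontinuous and bounded away from $0$. The function $(\lambda R^2)^{-1}u(t+R^2\cdot,x+R\,\cdot)$ satisfies the hypotheses of Lemma \ref{CYL}.

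We now cover the set $\{t:Y_t\ge\vartheta\lambda\}$ along the path. Let $\theta'_0=0$ and $\theta_i=\inf\{t\ge\theta'_{i-1}:Y_t\ge\vartheta\lambda\}$. If $\theta_i<\infty$, let $R_i=R(Z_{\theta_i})$, and let $\theta_i'$ be the first exit time after $\theta_i$ from $Q_{4R_i}(Z_{\theta_i})$. The intervals $[\theta_i,\theta_i')$ are disjoint, almost surely finite in number, and cover that set. The strong Markov property and the two bounds of Lemma \ref{CYL} give
\begin{equation}\label{good}
\int_{\vartheta\lambda}^{N\lambda}\mu(s)\,ds\le\E\int_0^\infty(Y_t\wedge N\lambda)\1_{\{Y_t\ge\vartheta\lambda\}}dt\le C\lambda\sum_i\E[R_i^2;\,\theta_i<\infty]\le C\lambda\,\mu(\kappa\lambda).
\end{equation}

Multiply \eqref{good} by $\lambda^{\nu-1}$, with $0<\nu\le1$, and integrate over $\lambda\ge\lambda_0$. We obtain
$$\Big(\int_{1/N}^{1/\vartheta}v^{\nu-1}dv\Big)\int_{N\lambda_0}^\infty s^\nu\mu(s)\,ds\le C_1\int_0^\infty s^\nu\mu(s)\,ds,$$
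where $C_1$ is independent of $N$ and $\nu$. The first factor tends to $\log(N/\vartheta)$ as $\nu\downarrow0$. Choose $N$, and then $\nu$, so that it exceeds $2C_1$. All the integrals are finite, so absorption gives
$$\int_0^\infty s^\nu\mu(s)\,ds\le2\int_0^{N\lambda_0}s^\nu ds\le C.\qedhere$$
\end{proof}

\section{Stability of the Densities}\label{S3}
Throughout this section we assume \A{H}, and we prove \A{S}. We take $s=0$.

\subsection{Stability for Smooth Coefficients.}
Let $a,a'\in\cS(K)$ and $a_\theta=a+\theta(a'-a)$ for $\theta\in[0,1]$. For $g\in C_c^\infty((0,T)\times\R^d)$ with $|g|\le1$, set $u_\theta(z)=\E^{a_\theta}_z\int_t^\infty g(Z_s)ds$. It\^o's formula gives
$$(u_{\theta'}-u_\theta)(0,x)=\frac{\theta'-\theta}2\,\E^{a_{\theta'}}_{0,x}\int_0^T[(a'-a):D^2u_\theta](Z_t)\,dt.$$
The law depends continuously on $\theta'$, so
\begin{equation}\label{der}
\partial_\theta u_\theta(0,x)=\frac12\E^{a_\theta}_{0,x}\int_0^T[(a'-a):D^2u_\theta](Z_t)\,dt.
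\end{equation}
Put $\nu'=1+1/\nu$. Apply H\"older's inequality and Proposition \ref{CZ}, and take the supremum over $g$. This yields
\begin{equation}\label{star}
\int_0^T\|(p_a-p_{a'})(0,t,x,\cdot)\|_{L^1}dt\le C(T)\sup_\theta\Big(\E^{a_\theta}_{0,x}\int_0^T|a-a'|^{\nu'}(Z_t)\,dt\Big)^{1/\nu'}.
\end{equation}
By \A{E1}, this proves \eqref{TV} with $q_0=(d+1)\nu'$.

For \eqref{W1} we may take $t=1$ and $f\in C_b^\infty$. Formula \eqref{der} also holds for $u_\theta(z)=\E^{a_\theta}_zf(X_1)$, with $T=1$. Let $f_k$ be a mollification of $f$ at scale $2^{-k}$. Then $|D^2f_k|\le C2^k$, and $|u_\theta-f_k|\le C2^{-k}$ for times in $[1-4^{-k},1]$.

Let $J_k=[1-4^{-k},1-4^{-k-1}]$. Choose a cut-off $\chi_k(t)$ equal to $1$ on $J_k$ and vanishing near $1$, with $|\chi_k'|\le C4^k$. Then $|\cP_{a_\theta}(\chi_k(u_\theta-f_k))|\le C2^k$ after time $1-4^{-k}$. Proposition \ref{CZ} and the Markov property give $\E\int_{J_k}|D^2u_\theta|(Z_t)dt\le C2^{-k}$. Summing over $k\ge0$ proves \eqref{W1}.

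\subsection{Measurable Coefficients and Weak Uniqueness.}
Let $a\in\cM(K)$ and let $X$ be any weak solution from $(0,x)$. Let $m(t,y)$ be its density, extended by $0$ for $t<0$. We regularize as in Figalli \cite{Fig}. Let $\varrho$ be the probability density on $\R^{1+d}$ proportional to $\exp(-\sqrt{1+|z|^2})$, and put
$$\varrho_\varepsilon=\varepsilon^{-d-1}\varrho(\cdot/\varepsilon),\qquad m_\varepsilon=m*\varrho_\varepsilon,\qquad a_\varepsilon=\frac{(am)*\varrho_\varepsilon}{m_\varepsilon}.$$
Each derivative of $\varrho$ is bounded by a multiple of $\varrho$, and $K$ is convex. Hence $a_\varepsilon\in\cS(K)$. Moreover $a_\varepsilon\to a$ a.e.\ on $\{m>0\}$.

Take $g\in C_c^\infty((0,\infty)\times\R^d)$ and $u_\varepsilon(z)=\E^{a_\varepsilon}_z\int_t^\infty g(Z_s)ds$. By It\^o's formula for $X$,
$$\int m_\varepsilon g=-\int m_\varepsilon\cP_{a_\varepsilon}u_\varepsilon=-\int m\,\cP_a(u_\varepsilon*\varrho_\varepsilon)=(u_\varepsilon*\varrho_\varepsilon)(0,x).$$
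The functions $u_\varepsilon$ are uniformly bounded and, by \A{E2}, uniformly H\"older continuous. Therefore
\begin{equation}\label{approx}
\int mg=\lim_{\varepsilon\to0}\E^{a_\varepsilon}_{0,x}\int_0^\infty g(Z_t)\,dt.
\end{equation}
Let $\Gamma\subset(0,\infty)\times\R^d$ be compact with positive measure. By \eqref{approx} and \A{E3}, $\int mg$ is bounded below by a positive constant over all $g\ge\1_\Gamma$. Thus $m>0$ a.e.\ for $t>0$, and $a_\varepsilon\to a$ a.e.\ there.

A second weak solution yields in the same way coefficients $a'_\varepsilon\to a$ a.e. By \A{E1} and tightness, the right-hand side of \eqref{star} for the pair $(a_\varepsilon,a'_\varepsilon)$ tends to $0$. By \eqref{approx}, the two solutions have the same law at almost every time, and hence at every time by path continuity. This holds for all starting points, so weak uniqueness follows from \cite[Theorem 6.2.3]{SV}.

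Finally, mollify $a,a'\in\cM(K)$ with a common kernel. This does not increase $\|a-a'\|_{L^q}$, and the laws converge by \A{E1} and uniqueness. So \eqref{TV} and \eqref{W1} pass to the limit, and \A{H} implies \A{S}.

\section{Instability of the Laws}\label{S4}
\subsection{Attainable Pairs.}\label{S41}
To serve both theorems, this subsection and Proposition \ref{NU} are written for two frameworks. Each comes with a \textit{clock} $S$.
\begin{trivlist}
\item[\A{F1}] Coefficients may depend on time, and $S(t,x)=t$.
\item[\A{F2}] All matrices are diagonal with first entry $1$, all coefficients are independent of time, and $S(t,x)=x_1$. Here $S(Z)$ is a standard Brownian motion.
\end{trivlist}
For $a\in\cS(K)$, define the mean covariance
$$V^a_h(z)=\frac1h\E^a_z\int_t^{t+h}a(Z_s)\,ds=\frac1h\E^a_z[(X_{t+h}-x)(X_{t+h}-x)^*].$$
For $a_n,c\in\cS(K)$, write $a_n\Rightarrow c$ if
$$\sup_z|\E^{a_n}_zf(X_{t+T}-x)-\E^c_zf(X_{t+T}-x)|\to0$$
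for all $T>0$ and all smooth $f$ whose derivatives of order at least two are bounded. In particular $V_T^{a_n}\to V_T^c$ uniformly.

\begin{LEMME}[Convergence criterion]\label{CRIT}
Let $h_n\to0$ and $e_n=|V^{a_n}_{h_n}-c|$. Suppose that for every $T$,
$$\sup_z\E^{a_n}_z\Big[h_n\sum_{0\le kh_n<T}e_n(Z_{t+kh_n})\Big]\to0.$$
Then $a_n\Rightarrow c$.
\end{LEMME}
\begin{proof}
Fix $z$ and let $u(s,y)=\E^c_{s,y}f(X_{t+T}-x)$. The function $D^2u$ is bounded and Lipschitz, uniformly in $z$. By It\^o's formula,
$$\E^{a_n}_zf(X_{t+T}-x)-u(z)=\frac12\E_z^{a_n}\int_t^{t+T}[(a_n-c):D^2u](Z_s)\,ds.$$
Cut the integral into steps of length $h_n$, and freeze $c$ and $D^2u$ at the beginning of each step. The total error, including the last incomplete step, is $O(\sqrt{h_n})$. The conditional mean of the $k$-th frozen term is $O(h_ne_n(Z_{t+kh_n}))$.
\end{proof}

For $\delta>0$, let $\cR_\delta=\cR_\delta(K)$ be the set of pairs $(A,A')\in K^2$ with the following property. For every $\eta>0$ there are $a,a'\in\cS(K)$ and $h>0$ such that
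$$\|a-a'\|_\infty\le\delta,\qquad\|V^a_h-A\|_\infty+\|V^{a'}_h-A'\|_\infty\le\eta.$$
We then say that $(a,a')$ \textit{realizes} $(A,A')$ with error $\eta$. By a parabolic dilation, $h$ can be prescribed. Set $\cR_0=\bigcap_{\delta>0}\cR_\delta$. Taking $\delta=\eta=h=1/n$ and using Lemma \ref{CRIT}, we see that
\begin{equation}\label{R0}
(A,A')\in\cR_0\quad\text{gives}\quad a_n\Rightarrow A,\quad a'_n\Rightarrow A',\quad\|a_n-a'_n\|_\infty\to0.
\end{equation}

\begin{LEMME}[Convexity and gluing]\label{GLUE}
Let $\delta>0$.
\begin{itemize}
\item[(a)] $\cR_\delta$ is closed and convex. It contains every pair in $K^2$ with $|A-A'|\le\delta$.
\item[(b)] Let $c,c'\in\cS(K)$ satisfy $(c(z),c'(z))\in\cR_\delta$ for all $z$. Then there are $a_n,a'_n\in\cS(K)$ with $\|a_n-a_n'\|_\infty\le\delta$, $a_n\Rightarrow c$ and $a'_n\Rightarrow c'$. Moreover $a_n\to c$ pointwise in the interior of $\{c=c'\}$.
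\item[(c)] If in addition $V^c_T\to A$ and $V_T^{c'}\to A'$ uniformly as $T\to\infty$, then $(A,A')\in\cR_\delta$.
\end{itemize}
\end{LEMME}
\begin{proof}
(a) Only convexity needs a proof. For $i=0,1$, let $(a^i,a'^i)$ realize $(A^i,A'^i)$ with error $\eta$ and $h=1$. Given $\theta\in(0,1)$, choose a smooth $1$-periodic $\chi:\R\to[0,1]$ with mean $\theta$, equal to $0$ or $1$ outside two intervals of length $\eta$ per period. Put
$$a=\chi(S/L)a^1+(1-\chi(S/L))a^0,$$
and define $a'$ in the same way. Then $\|a-a'\|_\infty\le\delta$.

Take $L$ large and irrational. If $S(z)/L$ is at distance at least $\eta$ from the transition intervals, then with probability close to $1$ the process sees only one of the $a^i$ during a unit of time. So $V_1^a(z)$ is within $2\eta$ of the corresponding $A^i$. The law of $S(Z_{t+k})/L$ modulo $1$, averaged over the integers $0\le k<T$, tends to the uniform law as $T\to\infty$, uniformly in $z$. Hence
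$$V_T^a(z)=\frac1T\sum_{k<T}\E^a_zV_1^a(Z_{t+k})$$
is within $C\eta$ of $\theta A^1+(1-\theta)A^0$ for large integers $T$. The same holds for $a'$.

(b) Let $\eta=1/n$ and $h=\eta^5$. Cut $\R^{1+d}$ (or $\R^d$ under \A{F2}) into cubes of side $\eta$ with centres $z_j$. Let $G_k$ be the $k\eta^2$-neighbourhood of the grid hyperplanes. Take a smooth partition of unity $(\chi_j)$ made of translates of one function, where $\chi_j$ is supported within distance $C\eta$ of $z_j$ and equals $1$ on the $j$-th cube minus $G_1$.

Choose a finite $\eta$-net of $\cR_\delta$ that contains an $\eta$-net of the diagonal of $K^2$. Pick a net point within $\eta$ of $(c,c')(z_j)$, and realize it by $(a^j,a'^j)$ with error $\eta$ at time scale $h$. When $c(z_j)=c'(z_j)$, pick a diagonal point and realize it by constants. Only finitely many pairs are used, so
$$a_n=\sum_j\chi_ja^j,\qquad a'_n=\sum_j\chi_ja'^j$$
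belong to $\cS(K)$. They are $\delta$-close, and the pointwise convergence is clear.

A process started outside $G_2$ reaches $G_1$ within time $h$ with probability at most $Ch/\eta^4=C\eta$. Thus $|V_h^{a_n}-c|=O(\eta)$ outside $G_2$. For large $n$, a process started in $G_2$ stays in $G_3$ during time $h$ with probability at least $1/2$. So by \A{E1},
$$\E_z^{a_n}\Big[h\sum_{kh<T}\1_{G_2}(Z_{t+kh})\Big]\le2\,\E_z^{a_n}\int_t^{t+T+1}\1_{G_3}(Z_s)\,ds\le C(T)\eta^{1/(d+1)}.$$
Lemma \ref{CRIT} gives $a_n\Rightarrow c$, and likewise $a_n'\Rightarrow c'$.

(c) Take $T$ large, and then $n$ large in (b).
\end{proof}

\subsection{Amplification of Perturbations.}
We work under \A{F1} and assume that \A{H} fails for some $K_0$, $T$ and $f$. Fix $A\in U$. Enlarging $K_0$, we may assume that it contains a ball centred at $A$.

Call $a\in\cS(K_0)$ a \textit{cell} if it is $2\pi$-periodic in space and periodic in time. We recall some standard facts of periodic homogenization \cite{BLP}, writing $\langle\cdot\rangle$ for the average over a period. A cell has a unique positive periodic solution $m_a$ of the forward equation with $\langle m_a\rangle=1$. As $h\to\infty$, $V_h^a$ converges uniformly to $\overline a=\langle m_aa\rangle$. For $M\in\Sd$, a \textit{corrector} is a solution of $\cP_a\varphi=0$ of the form
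$$\varphi=\tfrac12Mx\cdot x-\beta t+\text{a periodic function}.$$

Let $\psi$ be a smooth $\Sd$-valued field with the same periods as $a$, and with $|\psi|\le1$. The map $s\mapsto\overline{a+s\psi}$ is $C^1$ near $0$. Denote its derivative at $0$ by $r(a,\psi)$. Integrating $\cP_{a+s\psi}\varphi=\frac s2\psi:D^2\varphi$ against $m_{a+s\psi}$ gives $M:\overline{a+s\psi}-2\beta=s\langle m_{a+s\psi}\,\psi:D^2\varphi\rangle$. Hence
\begin{equation}\label{resp}
M:r(a,\psi)=\langle m_a\,\psi:D^2\varphi\rangle.
\end{equation}

\begin{LEMME}[Cells with large response]\label{CELL}
The convex hull of the set of all $r(a,\psi)$ is $\Sd$.
\end{LEMME}
\begin{proof}
Fix $M$ with $|M|=1$. We construct cells and correctors for which $\langle m_a|D^2\varphi|\rangle$ is arbitrarily large. Taking $\psi=D^2\varphi/\sqrt{1+|D^2\varphi|^2}$ in \eqref{resp} then shows that $M:r$ is unbounded above. So the convex hull lies in no half-space, which proves the lemma.

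Given $N$, choose a space-periodic $a^0\in\cS(K_0)$ with
$$\E_{\rm un}^{a^0}\int_0^T|D^2u|(Z_t)\,dt>N,\qquad u(z)=\E^{a^0}_zf(X_T).$$
We may assume that $a^0=A$ for $t$ outside a compact subset of $(0,T)$. Indeed, replace $a^0$ by $A+\chi_k(t)(a^0-A)$ with cut-offs $\chi_k\uparrow\1_{(0,T)}$. The laws converge, and the Hessians converge locally uniformly for $0<t<T$ by the Schauder estimates. So the strict inequality persists for large $k$.

Put $q(x)=\frac12Mx\cdot x$. For $|\varepsilon|\le1$ and $t\le T$, let
$$\varphi(t,x)=\E^{a^0}_{t,x}(q+\varepsilon f)(X_T).$$
The function $\varphi-q$ is periodic in space, and at $t=0$ it is bounded independently of $a^0$. For $t\le0$ we can therefore write
$$\varphi=q-\tfrac t2A:M+\text{const}+w_t,$$
where $w$ has zero spatial mean and solves $\cP_Aw=0$. Furthermore $\|w_t\|_{C^2}\to0$ as $t\to-\infty$, uniformly in $a^0$ and $\varepsilon$. Since $f$ is a trigonometric polynomial, there is also a periodic solution $f_t$ of $\cP_Af_t=0$, defined for all times, with $f_T=f$.

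We now close the period. Let $L>1$ and $\Theta=L+T+1$. Let $\chi(t)$ be a fixed smooth function rising from $0$ near $T$ to $1$ near $T+1$. On $[T,T+1]$ define
$$\varphi=q-\tfrac{t-T}2A:M+(1-\chi)\varepsilon f_t+\chi w_{t-\Theta},\qquad a=A-\frac{2\,\cP_A\varphi}{M:D^2\varphi}\,M.$$
Here $\cP_A\varphi=\chi'(w_{t-\Theta}-\varepsilon f_t)$. We can thus fix $|\varepsilon|>0$ small and $L$ large, \emph{independently of $N$}, so that $M:D^2\varphi\ge1/2$ and $a\in K_0$ on this slab. By construction $\cP_a\varphi=0$ there, and $a=A$ near both ends of the slab.

Set $a=a^0$ on $[-L,T]$ and extend $a$ with period $\Theta$. This is a cell. The function $\varphi$ is smooth across $t=T$, and near $t=T+1$ it equals $\varphi(t-\Theta,\cdot)$ plus a constant. It therefore extends from $[-L,T+1]$ to a corrector for $M$.

The coefficient is constant on $[-L,0]$. Hence $m_a(0,\cdot)\ge1/2$ for $L$ large, again independently of $N$. Consequently
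$$\langle m_a|D^2\varphi|\rangle\ge\frac1{2\Theta}\,\E^{a^0}_{\rm un}\int_0^T|D^2\varphi|(Z_t)\,dt.$$
On $[0,T]$, the functions $\varphi$ given by the two signs of $\varepsilon$ differ by $2|\varepsilon|u$. For one of the signs, the right-hand side is thus at least $|\varepsilon|N/(2\Theta)$.
\end{proof}

\begin{PROP}[Iterated amplification]\label{AMP}
There are $K\subset U$ and $\rho_0>0$ such that $(A,A+e)\in\cR_0(K)$ for all $|e|\le\rho_0$.
\end{PROP}
\begin{proof}
Let $K\subset U$ be a compact convex neighbourhood of $K_0$. Choose $\theta\in(0,1)$ so small that
$$\frac{B_1-\theta B_2}{1-\theta}\in K\qquad\text{for all }B_1,B_2\in K_0.$$
Let $(e_i)_{i\le n}$ be an orthonormal basis of $\Sd$. By Lemma \ref{CELL}, we can write each $4n\theta^{-2}e_i$ as a finite convex combination $\sum_jw_{ij}\,r(a^{ij},\psi^{ij})$. For small $s=\sum_is_ie_i$, put
$$\Phi(s)=\frac1n\sum_{i,j}w_{ij}\,\overline{a^{ij}+s_i\psi^{ij}}.$$
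Then $\Phi(0)\in K_0$ and $D\Phi(0)=4\theta^{-2}\,{\rm Id}$. By the inverse function theorem there is a small $\rho_0>0$ such that, for all $\rho\le\rho_0$,
\begin{equation}\label{onto}
\{\theta(\Phi(s)-\Phi(0)):\ |s|\le\theta\rho\}\supset\{e:\ |e|\le2\rho\}.
\end{equation}

Now fix $\delta>0$, noting that $\rho_0$ does not depend on it. Suppose that $(A,A+e)\in\cR_\delta$ for all $|e|\le\rho$, where $\rho\le\rho_0$. For $B\in K_0$, put $B_*=(B-\theta A)/(1-\theta)$. By convexity,
$$(B,B+\theta e)=\theta(A,A+e)+(1-\theta)(B_*,B_*)\in\cR_\delta.$$
So for $|s|\le\theta\rho$, each pair $(a^{ij},a^{ij}+s_i\psi^{ij})$ takes its values in $\cR_\delta$. Parts (c) and (a) of Lemma \ref{GLUE} give $(\Phi(0),\Phi(s))\in\cR_\delta$. Mix this pair, with weight $\theta$, with the diagonal pair at $(A-\theta\Phi(0))/(1-\theta)$. We get
$$\big(A,\ A+\theta(\Phi(s)-\Phi(0))\big)\in\cR_\delta.$$
By \eqref{onto}, our supposition holds with $2\rho$ in place of $\rho$. It holds trivially for $\rho=\delta\wedge\rho_0$. After finitely many doublings, it holds for $\rho_0$.
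\end{proof}

\subsection{Non-Uniqueness: Proof of Theorem \ref{T1}.}
It remains to make the approximating coefficients converge. The point is that a small difference can be concentrated on a small set.

\begin{PROP}[From instability to non-uniqueness]\label{NU}
Work under \A{F1} or \A{F2}. Let $E\ne\{0\}$ be a subspace of $\Sd$, let $K\subset A+E$, and let $\rho>0$. Suppose that $(A,A+e)\in\cR_0(K)$ for all $e\in E$ with $|e|\le\rho$. Let $K^r$ be the closed $r$-neighbourhood of $K$ in $A+E$, where $r>0$ is so small that its elements are positive definite. Then weak uniqueness fails from every starting point for some $a\in\cM(K^r)$. Under \A{F2}, $a$ is independent of time.
\end{PROP}
\begin{proof}
Fix $e\in E$ with $|e|=\rho$. Choose $\gamma\in(0,1/4]$ with $8\gamma\,{\rm diam}(K^r)\le r$, and set
$$\gamma_n=2^{-n}\gamma,\qquad\delta_n=\rho\gamma_n/2,\qquad K_n=K^{r(1-2^{-n})}.$$
We construct $c_n,c_n'\in\cS(K_n)$ with $\|c_n-c'_n\|_\infty\le\delta_n$ and
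\begin{equation}\label{ind}
\|V_1^{c_{n+1}}-V_1^{c_n}\|_\infty+\|V_1^{c'_{n+1}}-V_1^{c'_n}\|_\infty\le\frac{2^{-n}\rho}{10},\qquad\int|c_{n+1}-c_n|\,e^{-|z|}dz\le C\gamma_n.
\end{equation}
To start, let $(c_0,c_0')$ be a $\delta_0$-close pair that realizes $(A,A+e)$ with error $\rho/10$ and $h=1$.

Suppose $(c_n,c_n')$ is given. Let $J$ be a closed interval of length $\gamma_n$. Take a smooth $1$-periodic $\zeta:\R\to[0,1]$ equal to $1$ on $J$, with mean $\bar\zeta\le2\gamma_n$, and put $w=(\zeta-\bar\zeta)/(1-\bar\zeta)$. Then $w$ has mean zero, $w=1$ on $J$, $-4\gamma_n\le w\le1$, and $|w|$ has mean at most $8\gamma_n$. Take also a smooth $1$-periodic $\omega$ with mean $1$, supported in $J+\mathbb Z$, with $0\le\omega\le2/\gamma_n$. Define
$$\hat c=c_n+w(S/\varepsilon)(A-c_n),\qquad\hat c'=\hat c+\omega(S/\varepsilon)(c_n'-c_n).$$

By the choice of $\gamma$, $\hat c$ takes its values in $K_{n+1}$. Where $\omega(S/\varepsilon)\ne0$, we have $\hat c=A$ and $|\hat c'-A|\le\rho$. Elsewhere $\hat c'=\hat c$. So $(\hat c,\hat c')$ takes its values in $\cR_0(K_{n+1})$.

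Over a time $h=\sqrt\varepsilon$, the expected time average of a smooth periodic function of $S(Z)/\varepsilon$ tends to its mean as $\varepsilon\to0$, uniformly in the starting point. Lemma \ref{CRIT} thus gives $\hat c\Rightarrow c_n$ and $\hat c'\Rightarrow c_n'$. Also $\int|\hat c-c_n|e^{-|z|}dz\le C\gamma_n$ for small $\varepsilon$.

Fix a small $\varepsilon$ and apply Lemma \ref{GLUE}(b) to $(\hat c,\hat c')$ with $\delta=\delta_{n+1}$. The resulting sequence converges pointwise to $\hat c$ outside $\{S/\varepsilon\in J+\mathbb Z\}$, a set of $e^{-|z|}dz$-measure at most $C\gamma_n$. A late enough pair $(c_{n+1},c'_{n+1})$ of that sequence satisfies \eqref{ind}.

By \eqref{ind}, $c_n$ converges a.e.\ to some $a\in\cM(K^r)$, and $c'_n$ has the same limit. Fix any starting point. By \A{E1}, the two sequences of laws have limit points, and these solve the equation for $a$. Second moments pass to the limit. After one unit of time, the covariances of the two solutions are within $3\rho/10$ of $A$ and of $A+e$ respectively. The solutions are therefore different.
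\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
The two alternatives exclude each other. If \A{H} holds, Section \ref{S3} gives \A{S}. If it fails, Proposition \ref{AMP} and \eqref{R0} give \A{I}(i). Proposition \ref{NU}, with $E=\Sd$ and $r$ so small that $K^r\subset U$, gives \A{I}(ii).
\end{proof}

\section{The Critical Ellipticity: Proof of Theorem \ref{T2}}\label{S5}
\subsection{Lower Bound.}
We check \A{H} for $U=\{A:|A-\beta I|<\beta\}$, $\beta>0$, by the classical $L^2$ argument of Cordes. Norms are taken in $L^2((0,T)\times[0,2\pi]^d)$. If $v$ is smooth, periodic in space and vanishes at time $T$, integration by parts gives
$$\|D^2v\|=\|\Delta v\|\le\frac2\beta\Big\|\partial_tv+\frac\beta2\Delta v\Big\|\le\frac2\beta\|\cP_av\|+\frac{\|a-\beta I\|_\infty}\beta\|D^2v\|.$$
The last coefficient is less than $1$, uniformly for $a\in\cS(K)$. Hence $\|D^2v\|+\|\partial_tv\|\le C\|\cP_av\|$.

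Taking $v=u-f$ gives $\|D^2u\|\le C(T,f)$. Now take $v(z)=\E^a_z\int_t^Tg(Z_s)ds$, with $g$ smooth and periodic in space. Since $v(0,\cdot)=-\int_0^T\partial_tv\,dt$, we get
$$\E^a_{\rm un}\int_0^Tg(Z_t)\,dt\le C(T)\|g\|.$$
By approximation this applies to $g=|D^2u|$, which proves \A{H}.

With $\beta=(\Lambda+\Lambda^{-1})/2$, the class $U$ contains $U_\Lambda$ as soon as $\sqrt d\,(\Lambda^2-1)\le\Lambda^2+1$. This holds for every $\Lambda$ if $d=1$, and for $\Lambda=1+d^{-1/2}$ in general.

\subsection{Upper Bound.}
The mechanism is the following. Changing $n$ independent diffusivities by $\delta$ moves their joint invariant law by about $\delta\sqrt n$ in total variation. If $n$ other diffusivities depend on these coordinates with amplitude $\varepsilon$, their effective values move by about $\varepsilon\delta\sqrt n$. There is a gain once $\varepsilon\sqrt n$ is large, and the two groups can then exchange roles.

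Let $d\ge15000$, and put
$$n=\lfloor(d-1)/2\rfloor,\qquad\tau=n^{-1/2},\qquad\varepsilon=40\tau.$$
Note that $81\tau\le120/\sqrt d<1$. Let $I_1,I_2$ be disjoint subsets of $\{2,\dots,d\}$ of size $n$. Let $E_k$ be the space of diagonal matrices supported on $I_k$, and $E=E_1\oplus E_2$. In this subsection $\|\cdot\|$ is the operator norm. We work under \A{F2} with
$$K=\{I+e:\ e\in E,\ \|e\|\le2\varepsilon\}.$$

Fix $\delta>0$. Let $\mathcal H_k(\rho)$ be the statement that $(I,I+e)\in\cR_\delta$ for all $e\in E_k$ with $\|e\|\le\rho$.

\begin{LEMME}[Exchange between the blocks]\label{EXCH}
For $0<\rho\le\tau$, $\mathcal H_1(\rho)$ implies $\mathcal H_2(2\rho)$, and $\mathcal H_2(\rho)$ implies $\mathcal H_1(2\rho)$.
\end{LEMME}
\begin{proof}
By symmetry, assume $\mathcal H_1(\rho)$. Let $B\in I+E$ with $\|B-I\|\le\varepsilon$, and let $e\in E_1$ with $\|e\|\le\rho$. By convexity,
\begin{equation}\label{half}
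(B,B+e/2)=\tfrac12(I,I+e)+\tfrac12(2B-I,2B-I)\in\cR_\delta.
\end{equation}
Put $r=\rho/4$ and $F(x)=\sin\big(\tau\sum_{i\in I_1}\cos x_i\big)$. Choose $s_j\in[-1,1]$ for $j\in I_2$. Define diagonal fields $c,c'$ by
$$c_{ii}=1,\quad c'_{ii}=\frac1{1+r\cos x_i}\quad(i\in I_1),\qquad c_{jj}=c'_{jj}=1+\varepsilon s_jF(x)\quad(j\in I_2),$$
the other diagonal entries being $1$. Since $r/(1-r)\le\rho/2$, \eqref{half} shows that $(c,c')$ takes its values in $\cR_\delta$.

For both fields, the coordinates in $I_1$, taken modulo $2\pi$, are independent uniformly ergodic diffusions. Under $c$ their invariant law is uniform, and $F$ has mean zero. So $V_T^c\to I$ uniformly.

Under $c'$ each of these coordinates has invariant density $(1+r\cos x)/2\pi$, and $c'_{ii}$ has mean $1$. So $V_T^{c'}$ converges uniformly to $I+e$, where $e\in E_2$ has entries $\varepsilon s_j\overline F$. Here $\overline F={\rm Im}\,(\alpha+{\rm i}r\beta)^n$, with
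$$\alpha=\frac1{2\pi}\int_0^{2\pi}\cos(\tau\cos x)\,dx,\qquad\beta=\frac1{2\pi}\int_0^{2\pi}\cos x\,\sin(\tau\cos x)\,dx.$$

Taylor's formula gives $1-\tau^2/4\le\alpha\le1$ and $5\tau/12\le\beta\le\tau/2$. In particular $\alpha^n\ge3/4$. Since $r\sqrt n\le1/4$, the angle $\phi=n\arctan(r\beta/\alpha)$ satisfies $\frac5{16}r\sqrt n\le\phi\le\frac16$. Therefore
$$\overline F\ge\tfrac34\sin\phi\ge\frac{r\sqrt n}5=\frac{\rho\sqrt n}{20},\qquad\text{so that}\qquad\varepsilon\overline F\ge2\rho.$$
The $s_j$ are arbitrary, so Lemma \ref{GLUE}(c) gives $\mathcal H_2(2\rho)$.
\end{proof}

Both $\mathcal H_1(\rho)$ and $\mathcal H_2(\rho)$ hold trivially for $\rho=\tau(\delta\wedge1)$. By Lemma \ref{EXCH} they hold for $\rho=\tau$, whatever $\delta$ is. By convexity, $(I,I+e)\in\cR_0(K)$ for all $e\in E$ with $\|e\|\le\tau/2$.

Now apply \eqref{R0}, and Proposition \ref{NU} with $r=\tau$. We obtain both conclusions of \A{I} with diagonal, time-independent coefficients whose eigenvalues lie within $81\tau\le120/\sqrt d$ of $1$. In particular
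$$\Lambda_d\le\big(1-120/\sqrt d\big)^{-1},\qquad d\ge15000.$$
For each of the finitely many dimensions $3\le d<15000$, Nadirashvili \cite{Nad} provides a bounded, measurable, uniformly elliptic coefficient whose martingale problem has two solutions. So $\Lambda_d<\infty$ in these dimensions, and the upper bound holds for all $d\ge3$ with a universal $C_0$. This completes the proof of Theorem \ref{T2}. \qed

\begin{thebibliography}{BRS16}
\bibitem[BLP78]{BLP} A. Bensoussan, J.-L. Lions, G. Papanicolaou. \textit{Asymptotic Analysis for Periodic Structures}. North-Holland, 1978.
\bibitem[BRS16]{BRS} V. I. Bogachev, M. R\"ockner, S. V. Shaposhnikov. Distances between transition probabilities of diffusions and applications to nonlinear Fokker--Planck--Kolmogorov equations. \textit{J. Funct. Anal.} 271, 2016.
\bibitem[Caf89]{Caf} L. A. Caffarelli. Interior a priori estimates for solutions of fully non-linear equations. \textit{Ann. of Math.} 130, 1989.
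\bibitem[CFM05]{CFM} S. Conti, D. Faraco, F. Maggi. A new approach to counterexamples to $L^1$ estimates. \textit{Arch. Ration. Mech. Anal.} 175, 2005.
\bibitem[Cor56]{Cor} H. O. Cordes. \"Uber die erste Randwertaufgabe bei quasilinearen Differentialgleichungen zweiter Ordnung in mehr als zwei Variablen. \textit{Math. Ann.} 131, 1956.
\bibitem[Dok97]{Dok} N. Dokuchaev. Cordes conditions and some alternatives for parabolic equations and discontinuous diffusion, 1997. arXiv:0804.4519.
\bibitem[FK81]{FK} E. B. Fabes, C. E. Kenig. Examples of singular parabolic measures and singular transition probability densities. \textit{Duke Math. J.} 48, 1981.
\bibitem[Fig08]{Fig} A. Figalli. Existence and uniqueness of martingale solutions for SDEs with rough or degenerate coefficients. \textit{J. Funct. Anal.} 254, 2008.
\bibitem[Geh73]{Geh} F. W. Gehring. The $L^p$-integrability of the partial derivatives of a quasiconformal mapping. \textit{Acta Math.} 130, 1973.
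\bibitem[HRW23]{HRW} X. Huang, P. Ren, F.-Y. Wang. Probability distance estimates between diffusion processes and applications to singular McKean--Vlasov SDEs. arXiv:2304.07562.
\bibitem[KKM17]{KKM} V. Konakov, A. Kozhina, S. Menozzi. Stability of densities for perturbed diffusions and Markov chains. \textit{ESAIM Probab. Stat.} 21, 2017. arXiv:1506.08758.
\bibitem[Kry80]{K80} N. V. Krylov. \textit{Controlled Diffusion Processes}. Springer, 1980.
\bibitem[Kry87]{K87} N. V. Krylov. \textit{Nonlinear Elliptic and Parabolic Equations of the Second Order}. Reidel, 1987.
\bibitem[Kry04]{K04} N. V. Krylov. On weak uniqueness for some diffusions with discontinuous coefficients. \textit{Stochastic Process. Appl.} 113, 2004.
\bibitem[Kry07]{K07} N. V. Krylov. Parabolic and elliptic equations with VMO coefficients. \textit{Comm. Partial Differential Equations} 32, 2007.
\bibitem[Kry12]{K12} N. V. Krylov. Some $L_p$-estimates for elliptic and parabolic operators with measurable coefficients. \textit{Discrete Contin. Dyn. Syst. Ser. B} 17, 2012. Numbering as in arXiv:1201.4573.
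\bibitem[KS80]{KS} N. V. Krylov, M. V. Safonov. A property of the solutions of parabolic equations with measurable coefficients. \textit{Izv. Akad. Nauk SSSR Ser. Mat.} 44, 1980.
\bibitem[LST26]{LST} N. Q. Le, Q. Sun, H. V. Tran. Unbounded variation solutions for uniformly elliptic equations in nondivergence form in dimension three. arXiv:2608.13380.
\bibitem[LZ26]{LZ} J. Long, Z. Zhao. Optimal weighted $L^2$ Hessian estimates for parabolic equations under general diffusion marginals. arXiv:2608.16119.
\bibitem[Nad97]{Nad} N. Nadirashvili. Nonuniqueness in the martingale problem and the Dirichlet problem for uniformly elliptic operators. \textit{Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)} 24, 537--550, 1997.
\bibitem[Saf99]{Saf} M. V. Safonov. Nonuniqueness for second-order elliptic equations with measurable coefficients. \textit{SIAM J. Math. Anal.} 30, 1999.
\bibitem[Sim97]{Sim} L. Simon. Schauder estimates by scaling. \textit{Calc. Var. Partial Differential Equations} 5, 1997.
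\bibitem[SV79]{SV} D. W. Stroock, S. R. S. Varadhan. \textit{Multidimensional Diffusion Processes}. Springer, 1979.
\end{thebibliography}
\end{document}
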